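\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\def\om{\omega}
\def\eps{\epsilon}
\def\la{\lambda}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\sF{\mathcal F}
\def\cov{\mathrm{cov}}
\def\var{\mathrm{var}}
\def\bc{\beta_{\mathrm c}}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title{Uniqueness and threshold theorems for the\\
random-cluster model on finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every cluster-weight $q\ge1$, the supercritical random-cluster model
on a sequence of finite connected transitive graphs has a unique giant
cluster if and only if the sequence has no subsequence of the dense type
termed `molecular'. No bound on the degrees is assumed. In the absence
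of such a subsequence, the giant cluster appears at a sharp threshold,
and its density obeys a lower bound of mean-field type. It follows that
the Potts model on these graphs has a sharp ordering transition, beyond
which one colour dominates and the others are equally represented.
\end{abstract}

\section{Introduction}
The random graph of Erd\H os and R\'enyi acquires a giant component
abruptly, and thereafter has only one. Both features are now known to be
consequences of symmetry, so long as the edges are independent.

Let $G_n=(V_n,E_n)$ be finite, connected, simple, vertex-transitive
graphs, with $N=|V_n|\to\infty$ and with degree $d=d_n$. The
\emph{density} of a set $K$ of vertices is $\|K\|=|K|/N$, and $L_1$,
$L_2$ denote the densities of the two largest clusters of a random
subgraph. The sequence $(G_n)$ is called \emph{molecular} if
$\liminf d/N>0$ and there are automorphism-invariant sets
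$F_n\subseteq E_n$ such that
\be\label{mol}
|F_n|=\mathrm O(N),\qquad G_n\setminus F_n\text{ is disconnected}.
\ee
An example is given by two complete graphs joined by a perfect matching.
We call $(G_n)$ \emph{non-molecular} if none of its subsequences is
molecular. This is so whenever $d=\mathrm o(N)$.

Benjamini conjectured in 2001 that $L_2\to0$ for supercritical bond
percolation on transitive graphs of bounded degree; see also \cite{ABS}.
Easo and Hutchcroft \cite{EH} introduced molecular sequences, and proved
that this conclusion holds precisely in the non-molecular case. (They
fix also the number of components in \eqref{mol}. That number is
bounded, so this makes no difference.) Easo \cite{E} deduced that the
giant cluster of a non-molecular sequence has a sharp threshold.

The same questions arise for the random-cluster model with
cluster-weight $q>1$, where they concern the ordering of the Ising and
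Potts ferromagnets. Results for these models were announced in \cite{EH}
as forthcoming work, but we know of no proof that has appeared. Answers
are available for particular graphs, such as complete graphs \cite{BGJ}
and locally tree-like expanders; see \cite{BDS,MMS} for the spin models
on the latter, and \cite{LW} for the uniqueness of the giant cluster.

We answer both questions for all real $q\ge1$. The supercritical giant
cluster is unique if and only if $(G_n)$ is non-molecular
(Theorem \ref{uniq}). In that case there is a threshold
$\bc=\bc(G_n,q)$ for the inverse temperature, below which $L_1\to0$, and
such that
\be\label{intro}
L_1\ge1-\la^{-1/2}-\mathrm o(1),\qquad L_2=\mathrm o(1),
\ee
in probability, whenever $\beta\ge\la\bc$ with $\la>1$
(Theorem \ref{trans}).

The outline of the proof of uniqueness is that of \cite{EH}. One finds a
slightly smaller parameter at which $L_1$ is concentrated, and one shows
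that two giant clusters at the given parameter would contradict this.
Independence is used in \cite{EH} at both steps: for the first, through
sprinkling and the identification of influence with pivotality, and for
the second, through the standard coupling of two percolation processes.
When $q>1$, an edge can be influential without being pivotal, the density
can jump as the parameter varies, and the standard coupling is not
available. Our replacements are Lemma \ref{wire}, which bounds the effect
of conditioning a few edges to be open, and Lemma \ref{transfer}, which
rests on a coupling built while a cluster is being explored.

Section 2 concerns general monotonic measures. It contains a version of
Bourgain's theorem on coarse thresholds, obtained with the encoding by
independent variables of Graham and Grimmett \cite{GG}. The
random-cluster model is introduced in Section 3.

We prove in Section 4 that each event $\{L_1\ge\alpha\}$ has a sharp
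threshold, and uniqueness follows in Section 5. The phase transition and
the Potts model are the subjects of Section 6. A quantitative bound for
graphs of bounded degree is given in Section 7.

\section{Sampling a monotonic measure}
Let $E$ be a finite set of $m$ elements, which we call edges. An edge $e$
is \emph{open} in $\om\in\{0,1\}^E$ if $\om(e)=1$, and \emph{closed}
otherwise. We identify $\om$ with its set of open edges. Throughout this
section, $\mu$ is a strictly positive probability measure on $\{0,1\}^E$
that satisfies the FKG lattice condition, and $\mu(f)$ denotes
expectation. Such a measure is \emph{monotonic}: conditional on the
states of any set of edges, it is positively associated, and it is
stochastically increasing in those states. See \cite[Chapter 2]{G}.

The \emph{total influence} of an increasing function $f$ is
\[
I(f)=\cov(f,|\om|)=\sum_{e\in E}\cov(f,\om(e)),
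\]
a sum of non-negative terms. If opening an edge increases a function $g$
by at most $c$, then $c|\om|-g$ is increasing, and so (as in \cite{N})
\be\label{newman}
\cov(f,g)\le cI(f).
\ee
In particular, $\var f\le I(f)$ if $f$ is an increasing indicator
function.

Configurations will be built one edge at a time, in an order that may
depend on what has been seen, as in \cite{DRT}. Let $(\sF_i)$ be a
filtration on a probability space with measure $\PP$. Let $e_1,\dots,e_m$
be a random ordering of $E$, and $\xi$ a random configuration, such that
$e_i$ is $\sF_{i-1}$-measurable and $\xi(e_i)$ is $\sF_i$-measurable.
Write
\be\label{ai}
\mu_i=\mu\bigl(\,\cdot\mid\om(e_j)=\xi(e_j)\text{ for }j\le i\bigr),
\qquad a_i=\mu_{i-1}(e_i\text{ open}).
\ee

\begin{lem}\label{seq}
Let $\sigma\le m$ be a stopping time.
\begin{itemize}
\item[\rm(i)] If $\PP(\xi(e_i)=1\mid\sF_{i-1})=a_i$ for all $i$, then
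$\xi$ has conditional law $\mu_\sigma$ given $\sF_\sigma$. In particular,
$\xi$ has law $\mu$.
\item[\rm(ii)] If $\PP(\xi(e_i)=1\mid\sF_{i-1})\le a_i$ on the event
$\{i\le\sigma\}$, then $\EE\mu_\sigma(f)\le\mu(f)$ for every increasing
$f$.
\end{itemize}
\end{lem}

\begin{proof}
For any $f$, we have that
\[
\mu_i(f)-\mu_{i-1}(f)=(\xi(e_i)-a_i)
\bigl\{\mu_{i-1}(f\mid e_i\text{ open})
-\mu_{i-1}(f\mid e_i\text{ closed})\bigr\}.
\]
In case (i), $\mu_i(f)$ is therefore a martingale, with final value
$f(\xi)$. In case (ii), the term in braces is non-negative, and
$\mu_{i\wedge\sigma}(f)$ is a supermartingale.
\end{proof}

We shall use the following result of Bourgain, in the form for general
product spaces to be found in \cite[Section 10.5]{OD}. Here $\var_i$
denotes variance in the $i$th variable, the others being held fixed.

\begin{thm}[\cite{B,OD}]\label{bourgain}
For $C,v>0$, there exist $k<\infty$ and $\gamma>0$ with the following
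property. Let $F$ be a $\{0,1\}$-valued function of independent,
identically distributed, finite-valued variables $U_1,\dots,U_m$, with
$\var F\ge v$ and $\sum_i\EE\var_iF\le C$. There exist a set $T$ of at
most $k$ indices, and values $u_T$ of positive probability, such that
$|\EE(F\mid U_T=u_T)-\EE F|\ge\gamma$.
\end{thm}

(It suffices to know this for one small value of $v$. The general case
follows by applying it to the maximum, or the minimum, of a bounded
number of independent copies of $F$.) The counterpart for monotonic
measures is as follows.

\begin{thm}[Boosters]\label{boost}
Let $C,v,k,\gamma$ be as above, and let $f$ be an increasing indicator
function with $\var f\ge v$ and $I(f)\le C$ under $\mu$. There exists
$T\subseteq E$ with $|T|\le k$ such that
\[
\mu(f\mid T\text{ open})\ge\mu(f)+\gamma\quad\text{or}\quad
\mu(f\mid T\text{ closed})\le\mu(f)-\gamma.
\]
\end{thm}

\begin{proof}
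We encode $\mu$ as in \cite{GG}. Fix the ordering of $E$, let the $U_i$
be independent and uniform on $[0,1]$, and set $\xi(e_i)=1$ if and only
if $U_i\le a_i$. Then $\xi$ has law $\mu$. Only finitely many values of
the $a_i$ are possible, so $F=f(\xi)$ may be regarded as a function of
independent, identically distributed, finite-valued variables.

With the other variables held fixed, $F$ takes some value $F^1$ when
$U_i\le a_i$, and some value $F^0$ otherwise. By monotonicity and
induction over the later edges, $F^1\ge F^0$. Write $\om_{<i}$ for the
states of $e_1,\dots,e_{i-1}$. Then
\begin{align*}
\EE\var_iF&=\EE\bigl[a_i(1-a_i)(F^1-F^0)\bigr]
=\mu\bigl[\cov(f,\om(e_i)\mid\om_{<i})\bigr]\\
&=\cov(f,\om(e_i))
-\cov\bigl(\mu(f\mid\om_{<i}),\,\mu(\om(e_i)\mid\om_{<i})\bigr).
\end{align*}
The last covariance is that of two increasing functions. Hence
$\sum_i\EE\var_iF\le I(f)$, and Theorem \ref{bourgain} provides $T$ and
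$u_T$. We view $T$ as a set of edges.

Now hold $U_T$ equal to $u_T$. Given the past, an edge $e_i\notin T$ is
opened with probability $a_i$. By monotonicity, this is no greater than
the $\mu$-probability that $e_i$ is open given the past states off $T$,
and given that $T$ is open. Lemma \ref{seq}(ii), applied to
$\mu(\cdot\mid T\text{ open})$ on $E\setminus T$, gives that
\[
\EE(F\mid U_T=u_T)\le\EE\bigl(f(\xi\cup T)\mid U_T=u_T\bigr)
\le\mu(f\mid T\text{ open}).
\]
On exchanging the roles of open and closed, we find similarly that
$\EE(F\mid U_T=u_T)\ge\mu(f\mid T\text{ closed})$.
\end{proof}

\section{Random-cluster measures on transitive graphs}
Let $G=(V,E)$ be a finite, connected, simple, vertex-transitive graph with
$N\ge2$ vertices and degree $d$. Every orbit of edges under the
automorphism group meets every vertex, and hence
\be\label{orbit}
\text{every orbit of edges has at least $N/2$ members.}
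\ee
Let $\kappa(\om)$ be the number of open clusters of $\om$, and $K_x$ the
vertex-set of the cluster at $x$. We write $x\lra y$ if $y\in K_x$.
\emph{The number $q\in[1,\infty)$ is fixed from now on.} The
random-cluster measure with inverse temperature $\beta\in(0,\infty)$ is
given by
\[
\phi_\beta(\om)\propto(e^\beta-1)^{|\om|}q^{\kappa(\om)},
\qquad\om\in\{0,1\}^E.
\]
We often omit the subscript, and we write $p=1-e^{-\beta}$ and
$t=t(\beta)=\log(e^\beta-1)$.

The following facts may be found in \cite[Chapter 3]{G}. On any finite
multigraph, $\phi_\beta$ satisfies the FKG lattice condition. Conditional
on the states of any given edges, it is stochastically increasing in
$\beta$, and on the other edges it lies stochastically between the
product measures with densities $p/q$ and $p$. Furthermore,
\be\label{russo}
\frac d{dt}\phi(f)=I(f),\qquad
\frac{dt}{d\beta}=\frac1p\ge\max\Bigl\{1,\frac1\beta\Bigr\}.
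\ee

For $S\subseteq V$, let $E[S]$ be the set of edges with at least one
endpoint in $S$, and let $G-S$ be the subgraph induced by $V\setminus S$.
Suppose that the states of the edges in $E[S]$ are given, and that all
edges between $S$ and $V\setminus S$ are closed. Then the configuration
on $G-S$ has the same law as it does given that every edge of $E[S]$ is
closed. We refer to this as the \emph{Markov property}.

We say that $\beta$ is \emph{$\eps$-percolating} if
$\phi_\beta(L_1\ge\eps)\ge\eps$. Given graphs $(G_n)$ as in Section 1, a
sequence $(\beta_n)$ is \emph{supercritical} if there exists
$\eps\in(0,1)$ such that $(1-\eps)\beta_n$ is $\eps$-percolating for all
large $n$. The definition in \cite{EH} has $p$ in place of $\beta$. Since
$\beta$ is a convex function of $p$, a sequence which is supercritical in
that sense is supercritical in ours.

Let $Q=\sum_K\|K\|^2$, where the sum is over all clusters. This is an
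increasing function, and
$\phi(Q)=N^{-1}\sum_y\phi(x\lra y)$ for every $x$.

The next lemma is proved for $q=1$ in \cite{EH}, where its first step is
attributed to Schramm. We use the elementary fact that, if every closed
neighbourhood in a graph on $N$ vertices has at least $\eta N$ members,
then there are at most $1/\eta$ components, each of diameter at most
$3/\eta$. (Consider every third vertex of a geodesic.)

\begin{lem}\label{twopoint}
For $\eps\in(0,1)$, there exists $\tau=\tau(\eps,q)\in(0,1)$ such that,
if $N\ge2\eps^{-3}$ and $\beta$ is $\eps$-percolating, then $pd\ge\frac12$
and $\phi(x\lra y)\ge\tau$ for all $x,y\in V$.
\end{lem}

\begin{proof}
We have that $\sum_y\phi(x\lra y)\ge\eps^3N\ge2$. By counting paths, the
sum is at most $\sum_{j\ge0}(pd)^j$, whence $p\ge1/(2d)\ge1/(2N)$.

Let $\eta=\frac12\eps^3$, and form an auxiliary graph on $V$ by joining
$x$ and $y$ when $\phi(x\lra y)\ge\eta$. Its closed neighbourhoods have
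at least $\eta N$ members. We call its components \emph{blocks}. There
are at most $1/\eta$ blocks, and they are permuted by the automorphisms
of $G$. By positive association, two vertices of the same block are
connected with probability at least $a=\eta^{3/\eta}$.

Suppose that an edge of $G$ joins distinct blocks $B$ and $B'$. Its orbit
is shared equally between the images of the pair $\{B,B'\}$. By
\eqref{orbit}, at least $\frac12\eta^2N$ edges join $B$ to $B'$, and we
may choose a set $F$ of these with $\frac14\eta^2\le p|F|\le1$. Let
$x\in B$ and $y\in B'$, and let $Z$ be the number of open edges $uv\in F$,
with $u\in B$ and $v\in B'$, such that $u\lra x$ and $v\lra y$. Then
$\phi(Z)\ge a^2p|F|/q$. Since $Z$ is at most the number of open edges in
$F$, we have also that $\phi(Z^2)\le2p|F|$. Therefore,
\[
\phi(x\lra y)\ge\frac{\phi(Z)^2}{\phi(Z^2)}\ge\frac{a^4\eta^2}{8q^2}.
\]
Since $G$ is connected, a further use of positive association gives the
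claim with $\tau=\{a^4\eta^2/(8q^2)\}^{1/\eta}$.
\end{proof}

\section{A sharp threshold for the largest cluster}
In statements about sequences, the measure is that on $G_n$, and limits
are taken as $n\to\infty$. Note that a subsequence of a non-molecular
sequence is non-molecular.

\begin{thm}[Sharp density]\label{sharp}
Let $(G_n)$ be non-molecular, and let $\alpha>0$ and $\la>1$. If
$\liminf\phi_{\beta_n}(L_1\ge\alpha)>0$, then
$\phi_{\la\beta_n}(L_1\ge\alpha)\to1$.
\end{thm}

In view of Theorem \ref{boost}, the main task is to control the effect of
conditioning a bounded set $T$ to be open. Such conditioning merges
clusters, and it also changes the law of every other edge. We shall bound
both effects by that of conditioning the endpoints of $T$ to lie in large
clusters. Two lemmas are needed. For an edge $e=xy$, let
\[
D(e)=\phi\bigl(\|K_x\|\,\|K_y\|\,1_{\{x\nlra y\}}\bigr).
\]
A \emph{cluster function} is an increasing, automorphism-invariant
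function with values in $[0,1]$ that depends only on the partition of $V$
into clusters. Both $Q$ and $1_{\{L_1\ge\alpha\}}$ are of this type.

\begin{lem}\label{wire}
Let $\beta$ be $\eps$-percolating, and let $f$ be a cluster function. For
$T\subseteq E$ with $|T|\le k$, and $\delta\in(0,\eps]$,
\[
\phi(f\mid T\text{ open})-\phi(f)\le\Bigl(\frac q{\eps^4}\Bigr)^k
\Bigl\{2k\delta I(f)+\frac8{\delta^2}\sum_{e\in T}D(e)\Bigr\}.
\]
\end{lem}

\begin{lem}\label{edges}
Let $(G_n)$ be non-molecular. Suppose that $\beta_n$ is
$\eps$-percolating, and that $I(Q)\le C$ under $\phi_{\beta_n}$, where
$\eps$ and $C$ do not depend on $n$. Then $\max_eD(e)\to0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{wire}]
Let $h(s)=s\max\{1-s/\delta,0\}$, so that $0\le h\le\frac14\delta$, and let
\[
M=\frac1N\sum_{v\in V}\min\{1,\|K_v\|/\delta\}=1-\sum_Kh(\|K\|).
\]
Opening an edge increases $M$ by at most $\frac12\delta$. By
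\eqref{newman} and the invariance of $f$, for any vertex $v$,
\[
\frac1\delta\int_0^\delta\cov\bigl(f,1_{\{\|K_v\|\ge s\}}\bigr)\,ds
=\cov(f,M)\le\tfrac12\delta I(f).
\]
The integrand is non-negative and does not depend on $v$. We may
therefore choose $s\in[\frac12\delta,\delta]$ at which it is at most
$\delta I(f)$.

Let $W_v=\{\|K_v\|\ge s\}$, and let $W$ be the intersection of the $W_v$
over the endpoints $v$ of edges in $T$. By transitivity,
$\phi(W_v)\ge\eps^2$. Also, $\sum_v1_{W_v}-1_W$ is increasing, where the
sum is over the same endpoints. By positive association,
\be\label{W}
\phi(W)\ge\eps^{4k},\qquad\cov(f,1_W)\le2k\delta I(f).
\ee
Let $J$ be the event that $x\lra y$ for every $xy\in T$. Then
\be\label{WJ}
\phi(W\setminus J)\le\frac4{\delta^2}\sum_{e\in T}D(e).
\ee

Let $w(\om)=q^{\kappa(\om\cup T)-\kappa(\om)}$, noting that
$q^{-k}\le w\le1$. The probability measure $\psi$ proportional to $w\phi$
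is the random-cluster measure of the multigraph obtained by identifying
the two endpoints of each edge of $T$. It is thus positively associated.
Under $\psi$, the configuration $\om\cup T$ has law
$\phi(\cdot\mid T\text{ open})$. Writing $f^T(\om)=f(\om\cup T)$, we obtain
\be\label{ratio}
\phi(f\mid T\text{ open})-\phi(f)\le\psi(f^T\mid W)-\phi(f)
=\frac{\phi\bigl(w\{f^T-\phi(f)\}1_W\bigr)}{\phi(w1_W)}.
\ee
On $J$, we have that $w=1$ and $f^T=f$. The numerator of \eqref{ratio} is
therefore at most $\cov(f,1_W)+2\phi(W\setminus J)$. The denominator is at
least $q^{-k}\phi(W)$, and the lemma follows from \eqref{W}--\eqref{WJ}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edges}]
If $e=xy$ and $x\nlra y$, then $e$ is closed, and opening it increases $Q$
by $2\|K_x\|\,\|K_y\|$. By monotonicity,
\begin{align*}
\cov(Q,\om(e))&\ge\phi(e\text{ open})\,\phi(e\text{ closed})\,
\phi\bigl(Q(\om\cup\{e\})-Q(\om)\bigm|e\text{ closed}\bigr)\\
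&\ge\frac{2p}qD(e).
\end{align*}
Hence, by Lemma \ref{twopoint}, for large $n$,
\be\label{sumD}
\sum_{e\in E_n}D(e)\le qCd.
\ee

Suppose that, along a subsequence, there are edges $e_n$ with
$D(e_n)\ge\eta_0>0$. By \eqref{orbit} and \eqref{sumD}, $d\ge cN$ where
$c=\eta_0/(2qC)$. Let $k=\lceil6/c\rceil$.

Fix $\eta>0$, and let $F_n=\{e:D(e)>\eta\}$. This set is
automorphism-invariant, and $|F_n|\le qCN/\eta$. Since $(G_n)$ is
non-molecular, $G_n\setminus F_n$ is connected for all large $n$ in the
subsequence. It is regular, with degree at least $d-2qC/\eta\ge\frac12cN$
for large $n$, and so its diameter is at most $k$. Let $T$ be a shortest
path in this graph between the endpoints of $e_n$. By monotonicity and
Lemma \ref{wire},
\begin{align*}
2\eta_0\le\phi\bigl(Q(\om\cup T)\bigr)-\phi(Q)
&\le\phi(Q\mid T\text{ open})-\phi(Q)\\
&\le(q/\eps^4)^k\bigl(2k\delta C+8k\eta/\delta^2\bigr).
\end{align*}
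Since $k$ depends on neither $\delta$ nor $\eta$, we reach a contradiction
by choosing first $\delta$, and then $\eta$, sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $f=1_{\{L_1\ge\alpha\}}$, and suppose that the conclusion fails. After
passing to a subsequence, we may find $\eps\in(0,\min\{\alpha,\frac12\}]$
such that
\[
\eps\le\phi_\beta(f)\le1-\eps,\qquad\beta_n\le\beta\le\la\beta_n.
\]
Each such $\beta$ is $\eps$-percolating. By \eqref{russo} and the mean
value theorem, there exists $\beta_n'\in[\beta_n,\la\beta_n]$ at which
\be\label{coarse}
I(f)+I(Q)\le\frac2{\max\{\log\la,(\la-1)\beta_n\}}\le C,
\ee
where $C=2/\log\la$. We work henceforth at $\beta_n'$. Since
$I(f)\ge\var f\ge\frac12\eps$, the $\beta_n$ are bounded by \eqref{coarse},
and so $p$ is bounded away from $1$.

By Theorem \ref{boost}, there are constants $k$ and $\gamma>0$, and sets
$T_n$ of at most $k$ edges, such that for each $n$ one of
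\[
\phi(f\mid T_n\text{ open})-\phi(f),\qquad
\phi(f)-\phi(f\mid T_n\text{ closed})
\]
is at least $\gamma$. The first quantity tends to $0$, by Lemmas
\ref{wire} and \ref{edges} (let $n\to\infty$ and then $\delta\downarrow0$).
For the second, let $g$ be the indicator function that some edge of $T_n$
is open. The function $\sum_{e\in T_n}\om(e)-g$ is increasing, and
$\cov(f,\om(e))\le2C/N$ for every $e$, by \eqref{orbit}. Thus,
\[
\phi(f)-\phi(f\mid T_n\text{ closed})
=\frac{\cov(f,g)}{\phi(T_n\text{ closed})}\le\frac{2kC}{(1-p)^kN}\to0,
\]
a contradiction.
\end{proof}

It follows that $L_1$ is concentrated at most parameters.

\begin{thm}[Concentration]\label{conc}
Let $(G_n)$ be non-molecular, and let $b_n>0$. Every subsequence has a
further subsequence along which the limit
\[
\theta(\la)=\lim\phi_{\la b_n}(L_1)
\]
exists for all $\la>0$. The function $\theta$ is non-decreasing. At each
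of its continuity points, $L_1\to\theta(\la)$ in
$\phi_{\la b_n}$-probability along this subsequence.
\end{thm}

\begin{proof}
The subsequence is provided by Helly's selection theorem. Let $\theta$ be
continuous at $\la$, and let $\eta>0$. Suppose that
$\phi_{\la b_n}(L_1\ge\theta(\la)+\eta)$ does not tend to $0$. By Theorem
\ref{sharp}, applied along a further subsequence,
$\theta(\la')\ge\theta(\la)+\eta$ for all $\la'>\la$, which is impossible.
Thus the positive part of $L_1-\theta(\la)$ tends to $0$ in mean. So does
its negative part, since the mean of $L_1$ tends to $\theta(\la)$.
\end{proof}

\section{Uniqueness of the giant cluster}
The next theorem applies to every supercritical sequence, whether or not
$L_1$ is concentrated along it.

\begin{thm}[Uniqueness]\label{uniq}
Let $q\ge1$, and let $G_n$ be finite, connected, simple, vertex-transitive
graphs with $|V_n|\to\infty$. Then $(G_n)$ is non-molecular if and only if
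$L_2\to0$ in $\phi_{\beta_n}$-probability for every supercritical
sequence $(\beta_n)$.
\end{thm}

The proof depends on an inequality that converts concentration at one
parameter into uniqueness at all larger parameters.

\begin{lem}\label{transfer}
Let $0<\beta'\le\beta$ and $\alpha,\delta,\tau\in(0,1]$. If
$\phi_{\beta'}(x\lra y)\ge\tau$ for all $x,y\in V$, then
\[
\phi_\beta(L_2\ge\delta)\le\frac1{\delta^2}\Bigl\{\phi_{\beta'}(L_1<\alpha)
+\frac4{\alpha\tau}\,
\phi_{\beta'}\bigl(L_1\ge\alpha+\tfrac12\tau\delta\bigr)\Bigr\}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{transfer}]
Write $\phi=\phi_\beta$ and $\phi'=\phi_{\beta'}$. For $S\subseteq V$, let
$A_S$ be the increasing event that the configuration restricted to $G-S$
has a cluster with at least $\alpha N$ vertices. Let
\[
\rho=\max\{\phi'(A_S):\|S\|\ge\delta\}.
\]
We show first, by an argument from \cite{EH}, that
\be\label{rho}
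\rho\le\frac2{\alpha\tau}\,\phi'\bigl(L_1\ge\alpha+\tfrac12\tau\delta\bigr).
\ee
We may assume that $\rho>0$. Let $S$ attain the maximum. By averaging,
some vertex $v\notin S$ lies with $\phi'$-probability at least
$\alpha\rho$ in a cluster of $G-S$ having at least $\alpha N$ vertices.
Since $\phi'(|K_v\cap S|)\ge\tau|S|$, the event
$\{|K_v\cap S|\ge\frac12\tau|S|\}$ has probability at least $\frac12\tau$.
These two events are increasing, and together they imply that
$\|K_v\|\ge\alpha+\frac12\tau\delta$. This gives \eqref{rho}.

It remains to prove that, for $x,y\in V$,
\be\label{xy}
\phi\bigl(x\nlra y,\ \|K_x\|\ge\delta,\ \|K_y\|\ge\delta\bigr)
\le\phi'(L_1<\alpha)+2\rho.
\ee
Indeed, the average of the left side over $x$ and $y$ is at least
$\delta^2\phi(L_2\ge\delta)$.

We construct a pair $\om'\le\om$ by examining the edges one at a time. So
long as some unexamined edge has an endpoint that is equal to $x$, or is
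joined to $x$ by examined $\om$-open edges, we take as $e_i$ the first
such edge in a fixed ordering. Let $\sigma$ be the number of steps of this
kind. The edges $e_1,\dots,e_\sigma$ are then exactly those of $E[K]$,
where $K=K_x(\om)$. The remaining edges are examined in the fixed order.

Let $\sF_i$ be generated by the states of $e_1,\dots,e_i$ in the two
configurations. Define $\phi_i$, $a_i$ as in \eqref{ai} from $\phi$ and
$\om$, and define $\phi_i'$, $a_i'$ likewise from $\phi'$ and $\om'$. With
$U_i$ a fresh uniform variable on $[0,1]$, we set
\[
\om(e_i)=1_{\{U_i\le a_i\}},\qquad\om'(e_i)=1_{\{U_i\le a_i'\}}.
\]
By induction, $a_i'\le a_i$ and $\om'\le\om$. Lemma \ref{seq}(i) applies
to each configuration, so their laws are $\phi$ and $\phi'$.

Every cluster of $\om'$ is either contained in $K$ or disjoint from it.
Let $B$ be the event that $K$ contains a cluster of $\om'$ with density at
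least $\alpha$. If $L_1(\om')\ge\alpha$, then either $\om'\in A_K$ or $B$
occurs. We deal with these possibilities in turn.

The conditional law of $\om'$ given $\sF_\sigma$ is $\phi'_\sigma$, and
all edges leaving $K$ are closed in $\om'$. By the Markov property and
positive association, $\phi'_\sigma(A_K)\le\rho$ whenever
$\|K\|\ge\delta$. Hence,
\be\label{outside}
\PP\bigl(\om'\in A_K,\ \|K\|\ge\delta\bigr)\le\rho.
\ee

Next, let $S$ be a set of vertices with $x\notin S$ and $\|S\|\ge\delta$,
such that the event $H=\{K_y(\om)=S\}$ has positive probability. We claim
that, almost surely under $\PP(\cdot\mid H)$,
\be\label{dom}
\PP\bigl(\om'(e_i)=1\bigm|\sF_{i-1},H\bigr)\le a_i'
\qquad\text{on }\{i\le\sigma\}.
\ee
By Lemma \ref{seq}(i), $\PP(H\mid\sF_i)=\phi_i(H)$. Since $\om'(e_i)=1$
implies that $\om(e_i)=1$, Bayes' formula shows the left side of
\eqref{dom} to equal
\be\label{bayes}
a_i'\,\frac{\phi_{i-1}(H\mid e_i\text{ open})}{\phi_{i-1}(H)}
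=\frac{a_i'}{a_i}\,\phi_{i-1}(e_i\text{ open}\mid H).
\ee
When $i\le\sigma$, each of $e_1,\dots,e_i$ has an endpoint in $K$, and $K$
is disjoint from $S$ on the event $H$. Those of $e_1,\dots,e_i$ that lie
in $E[S]$ therefore join $S$ to its complement, and are closed. In
particular, \eqref{bayes} vanishes if $e_i\in E[S]$. Suppose that
$e_i\notin E[S]$. The event $H$ depends only on $E[S]$, and requires the
edges leaving $S$ to be closed. By the Markov property, and the positive
association of $\phi_{i-1}$,
\[
\phi_{i-1}(e_i\text{ open}\mid H)
=\phi_{i-1}\bigl(e_i\text{ open}\bigm|E[S]\text{ closed}\bigr)\le a_i.
\]
This proves \eqref{dom}.

On $B\cap H$, the edges examined by time $\sigma$ guarantee that
$\om'\in A_S$, so that $\phi'_\sigma(A_S)=1$. We apply Lemma \ref{seq}(ii)
under the measure $\PP(\cdot\mid H)$ to find that
\[
\PP(B\mid H)\le\EE\bigl(\phi'_\sigma(A_S)\bigm|H\bigr)\le\phi'(A_S)\le\rho.
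\]
By averaging over $S$,
\be\label{inside}
\PP\bigl(B,\ y\notin K,\ \|K_y(\om)\|\ge\delta\bigr)\le\rho.
\ee
Inequality \eqref{xy} is a consequence of \eqref{outside} and
\eqref{inside}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
Let $(G_n)$ be non-molecular, and suppose that $b_n=(1-\eps)\beta_n$ is
$\eps$-percolating for large $n$. It is enough to prove that $L_2\to0$
along any subsequence for which the limit $\theta$ of Theorem \ref{conc}
exists. Choose a continuity point $\la\in(1,(1-\eps)^{-1})$ of $\theta$,
and note that $\theta(\la)\ge\eps^2$. Let $\tau$ be as in Lemma
\ref{twopoint}, and let $0<\delta\le\eps^2$. We apply Lemma \ref{transfer}
with
\[
\beta=\beta_n,\qquad\beta'=\la b_n,\qquad
\alpha=\theta(\la)-\tfrac14\tau\delta.
\]
Both probabilities on its right side tend to $0$ by Theorem \ref{conc},
whence $\phi_{\beta_n}(L_2\ge\delta)\to0$.

Conversely, suppose that there is a molecular subsequence, along which
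$|F_n|\le CN$ and $G_n\setminus F_n$ is regular with degree $d'\ge cN$.
Along it we take $\beta_n=A/N$, where the constant $A$ is so large that
$\lfloor d'/2\rfloor p/q\ge2$ at the parameter $\frac12\beta_n$, for
large $n$. Consider product measure on $G_n\setminus F_n$ with this
density $p/q$. Until $d'/2$ vertices have been found, the exploration of
a cluster dominates a branching process with binomial family-sizes of
mean at least $2$. A given vertex therefore lies in a cluster of density
at least $c/2$ with probability at least $\frac12$. It follows that
$(\beta_n)$ is supercritical, provided that its remaining terms are chosen
sufficiently large.

Under $\phi_{\beta_n}$, the set $F_n$ is closed with probability at least
$(1-p)^{|F_n|}\ge e^{-AC}$. Given this event, the configuration dominates
the above product measure. By considering two components of
$G_n\setminus F_n$, we obtain that
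$\phi_{\beta_n}(L_2\ge c/2)\ge\frac14e^{-AC}$ for all large $n$ in the
subsequence.
\end{proof}

\section{The phase transition}
Theorem \ref{sharp} provides a threshold for each fixed density $\alpha$.
To obtain a threshold for the existence of a giant cluster, one must show
that these do not drift apart as $\alpha\downarrow0$.

\begin{thm}[Phase transition]\label{trans}
Let $q\ge1$, and let $(G_n)$ be non-molecular. There exist numbers
$\bc=\bc(G_n,q)>0$ such that the following hold.
\begin{itemize}
\item[\rm(i)] If $\beta_n\le\bc$, then $L_1\to0$ in
$\phi_{\beta_n}$-probability.
\item[\rm(ii)] If $\la>1$ and $\beta_n\ge\la\bc$, then, for every $\eta>0$,
\[
\phi_{\beta_n}\bigl(L_1\ge1-\la^{-1/2}-\eta,\ L_2\le\eta\bigr)\to1.
\]
\end{itemize}
\end{thm}

As in \cite{E}, we deduce this from a universal lower bound on the
density, by a diagonal argument. The bound is obtained from Theorem
\ref{uniq} and the ghost-field argument of Hutchcroft \cite{H}, a route
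which is mentioned for $q=1$ in \cite{E}.

We use the two-function OSSS inequality for monotonic measures
\cite{DRT,H}. This states that, if $f$ and $g$ are indicator functions,
$f$ is increasing, and $g$ is computed by a decision tree that queries
coordinate $e$ with probability $r_e$, then
\be\label{osss}
\cov(f,g)\le\sum_er_e\,\cov(f,\om(e)).
\ee

\begin{lem}\label{mf}
Let $(G_n)$ be non-molecular, and suppose that
$\liminf\phi_{b_n}(L_1)>0$. For $\la>1$ and $\eta>0$,
\[
\phi_{\la b_n}\bigl(L_1\ge1-\la^{-1/2}-\eta\bigr)\to1.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{mf}]
We may work along a subsequence for which the limit $\theta$ of Theorem
\ref{conc} exists. Fix $\alpha\in(0,\frac12\theta(1))$, so that $b_n$ is
$\alpha$-percolating for large $n$. Let $x$ be a vertex, and let
$f=1_{\{\|K_x\|\ge\alpha\}}$.

Let $\Lambda>0$ and $h=\Lambda/(\alpha N)$. Mark each vertex with
probability $1-e^{-h}$, independently of everything else. The joint law of
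the edges and the marks is monotonic. Let $g$ be the indicator function
that $K_x$ contains a marked vertex, and let $r=\phi(1-e^{-h|K_x|})$ be its
mean. One may compute $g$ by querying all marks, and then exploring the
clusters of the marked vertices. Each edge is queried with probability at
most $2r$, and the marks are uncorrelated with $f$. By \eqref{osss},
\be\label{ghost}
2rI(f)\ge\cov(f,g)\ge\phi(f)(1-e^{-\Lambda}-r).
\ee

Let $s>1$ be a continuity point of $\theta$, and take $\beta=sb_n$. This
sequence is supercritical. By Theorems \ref{conc} and \ref{uniq},
\[
\phi(f)=\phi\Bigl(\sum_K\|K\|1_{\{\|K\|\ge\alpha\}}\Bigr)\to\theta(s),
\qquad r\le\phi(L_1)+\frac\Lambda\alpha\phi(L_2)\to\theta(s).
\]
Since $\Lambda$ is arbitrary, \eqref{ghost} implies that
$\liminf I(f)\ge\frac12u(s)$, where $u=1-\theta$. By \eqref{russo} and
Fatou's lemma, for continuity points $1<s_1<s_2$,
\[
u(s_1)-u(s_2)\ge\int_{s_1}^{s_2}\frac{u(s)}{2s}\,ds
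\ge\tfrac12u(s_2)\log(s_2/s_1).
\]
Thus $u(s_2)\le u(s_1)/\{1+\frac12\log(s_2/s_1)\}$. We iterate this along
increasingly fine partitions by continuity points, and let
$s_1\downarrow1$, to find that $u(s)\le s^{-1/2}$ at every continuity point
$s>1$. The lemma follows from Theorem \ref{conc} and stochastic ordering,
on choosing such an $s$ slightly smaller than $\la$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
As $\beta$ increases, $\phi_\beta(L_1)$ increases continuously from $1/N$
to $1$. For $j\ge2$ and large $n$, choose $b_{n,j}$ at which it equals
$1/j$. Enumerate the rationals exceeding $1$ as $\la_1,\la_2,\dots$. By
Lemma \ref{mf}, there are $n_2<n_3<\cdots$ such that
\[
\phi_{\la_ib_{n,j}}\bigl(L_1\ge1-\la_i^{-1/2}-j^{-1}\bigr)\ge1-j^{-1},
\qquad i\le j,\ n\ge n_j.
\]
Set $\bc=b_{n,j}$ for $n_j\le n<n_{j+1}$. Then $\phi_{\bc}(L_1)\to0$, which
gives (i). The bound on $L_1$ in (ii) holds for rational $\la$, and hence
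for all $\la>1$ by stochastic ordering. This bound, applied with a smaller
value of $\la$, shows that $(\beta_n)$ is supercritical. The bound on $L_2$
now follows from Theorem \ref{uniq}.
\end{proof}

Suppose now that $q\ge2$ is an integer. The Potts measure on
$\{1,\dots,q\}^V$ gives to a colouring a probability proportional to
$e^{\beta j}$, where $j$ is its number of monochromatic edges. Let
$R\in[0,1]^q$ be the vector of the proportions of the $q$ colours. Write
$\mathbf e_1,\dots,\mathbf e_q$ for the unit coordinate vectors, and
$\mathbf u$ for their average.

\begin{thm}[Potts model]\label{potts}
Let $(G_n)$ be non-molecular, and consider the Potts model on $G_n$ with
inverse temperature $\beta_n$.
\begin{itemize}
\item[\rm(i)] If $\beta_n\le\bc$, then $R\to\mathbf u$ in probability.
\item[\rm(ii)] If $\la>1$ and $\beta_n\ge\la\bc$, then every subsequential
limit in law of $R$ has the form $\Theta\mathbf e_J+(1-\Theta)\mathbf u$,
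where $\Theta\ge1-\la^{-1/2}$, and $J$ is uniform on $\{1,\dots,q\}$ and
independent of $\Theta$.
\item[\rm(iii)] Every subsequence has a further subsequence along which,
for all but countably many $\la>1$, the law of $R$ at $\beta_n=\la\bc$
converges to such a limit with $\Theta$ constant.
\end{itemize}
\end{thm}

\begin{proof}
The Potts model is obtained by giving independent uniform colours to the
clusters of $\phi_\beta$; see \cite[Section 1.4]{G}. Let $J$ be the colour
of a largest cluster. Then
$R=L_1\mathbf e_J+(1-L_1)\mathbf u+Z$, where, given $\om$, the vector $Z$
is a sum of independent centred contributions from the other clusters. The
conditional mean of $|Z|^2$ is at most the sum of the squares of their
densities, and hence at most $L_2$. The three parts follow from Theorem
\ref{trans}, and from Theorem \ref{conc} with $b_n=\bc$.
\end{proof}

\section{Graphs of bounded degree}
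When the degree is bounded, Lemma \ref{transfer} gives a rate. In place of
Section 4 we use the influence theorem of Graham and Grimmett \cite{GG}.
This asserts that, for $\mu$ as in Section 2 and any increasing event $A$,
some edge $e$ satisfies
\be\label{gg}
\mu(A\mid e\text{ open})-\mu(A\mid e\text{ closed})
\ge c_0\min\{\mu(A),1-\mu(A)\}\frac{\log|E|}{|E|},
\ee
where $c_0>0$ is an absolute constant.

\begin{thm}\label{rate}
Let $\eps\in(0,\frac12]$ and $B<\infty$. There exists $c=c(\eps,B,d,q)>0$
such that, if $\beta_0\le B$ is $\eps$-percolating for $G$, and
$\beta\ge(1+\eps)\beta_0$, then
\[
\phi_\beta(L_2\ge\delta)\le\frac{N^{-c\delta}}{c\delta^2},
\qquad0<\delta\le1.
\]
\end{thm}

In particular, $L_2=\mathrm O(\log\log N/\log N)$ with probability tending
to $1$. The corresponding bound of \cite{EH}, for $q=1$, has order
$(\log N)^{-1/2}$.

\begin{proof}
We may assume that $N$ is large, and we take $\tau$ from Lemma
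\ref{twopoint}. Measures are indexed in this proof by $t$, which ranges
over the interval of length $\ell=\log(1+\eps)$ beginning at $t(\beta_0)$.
By \eqref{russo}, this interval lies below $t((1+\eps)\beta_0)$. Throughout
it, $\var\,\om(e)\ge p(1-p)/q\ge e^{-2B}/(2dq)$. Let $A$ be a non-trivial,
increasing, automorphism-invariant event. By \eqref{orbit}, inequality
\eqref{gg} holds for at least $|E|/d$ edges. Hence, for some
$c_1=c_1(B,d,q)>0$,
\be\label{logit}
\frac d{dt}\log\frac{\phi_t(A)}{1-\phi_t(A)}\ge c_1\log N.
\ee

Let $\alpha(t)=\max\{\alpha:\phi_t(L_1\ge\alpha)\ge\eps\}$, a
non-decreasing function with values in $[\eps,1]$. Divide the interval
into $k=\lceil4/(\tau\delta)\rceil$ equal parts. On one of these, say
$[a,b]$, we have that $\alpha(b)-\alpha(a)\le\frac14\tau\delta$. With
$\alpha=\alpha(a)$,
\[
\phi_a(L_1\ge\alpha)\ge\eps,\qquad
\phi_b\bigl(L_1\ge\alpha+\tfrac12\tau\delta\bigr)<\eps.
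\]
By \eqref{logit}, each of the events $\{L_1<\alpha\}$ and
$\{L_1\ge\alpha+\frac12\tau\delta\}$ has probability at most
$\eps^{-1}N^{-c_1\ell/(2k)}$ at $t=\frac12(a+b)$. Since
$k\le5/(\tau\delta)$, the claim follows from Lemma \ref{transfer}, with
$\beta'$ the parameter corresponding to this midpoint.
\end{proof}

Two questions are not addressed by these arguments. We have not identified
the limit of $\bc(G_n,q)$ when $G_n$ converges locally to an infinite
graph. Nor have we determined whether the countable exceptional set of
Theorem \ref{potts}(iii) can be non-empty, which is to ask whether the
density of the giant cluster can jump inside the ordered phase. By Theorem
\ref{uniq}, the giant cluster would remain unique at any such jump.

\begin{thebibliography}{99}
\bibitem{ABS} N.~Alon, I.~Benjamini, A.~Stacey, Percolation on finite graphs
and isoperimetric inequalities, \emph{Ann. Probab.} 32 (2004), 1727--1745.
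\bibitem{BDS} A.~Basak, A.~Dembo, A.~Sly, Potts and random cluster measures
on locally regular-tree-like graphs, arXiv:2312.16008.
\bibitem{BGJ} B.~Bollob\'as, G.~R.~Grimmett, S.~Janson, The random-cluster
model on the complete graph, \emph{Probab. Theory Related Fields} 104
(1996), 283--317.
\bibitem{B} J.~Bourgain, On sharp thresholds of monotone properties,
appendix to E.~Friedgut, Sharp thresholds of graph properties, and the
$k$-SAT problem, \emph{J. Amer. Math. Soc.} 12 (1999), 1017--1054.
\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, V.~Tassion, Sharp phase
transition for the random-cluster and Potts models via decision trees,
\emph{Ann. of Math.} 189 (2019), 75--99.
\bibitem{E} P.~Easo, Existence of a percolation threshold on finite
transitive graphs, arXiv:2208.09501.
\bibitem{EH} P.~Easo, T.~Hutchcroft, Supercritical percolation on finite
transitive graphs I: Uniqueness of the giant component, arXiv:2112.12778.
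\bibitem{GG} B.~T.~Graham, G.~R.~Grimmett, Influence and sharp-threshold
theorems for monotonic measures, \emph{Ann. Probab.} 34 (2006), 1726--1745.
\bibitem{G} G.~R.~Grimmett, \emph{The Random-Cluster Model}, Springer,
Berlin, 2006.
\bibitem{H} T.~Hutchcroft, New critical exponent inequalities for
percolation and the random cluster model, \emph{Probab. Math. Phys.} 1
(2020), 147--165; arXiv:1901.10363.
\bibitem{MMS} A.~Montanari, E.~Mossel, A.~Sly, The weak limit of Ising
models on locally tree-like graphs, \emph{Probab. Theory Related Fields}
152 (2012), 31--51.
\bibitem{N} C.~M.~Newman, Normal fluctuations and the FKG inequalities,
\emph{Comm. Math. Phys.} 74 (1980), 119--128.
\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge
University Press, 2014.
\bibitem{LW} \emph{Local weak limits of the random-cluster model},
preprint (2026), arXiv:2612.19376.
\end{thebibliography}
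\end{document}
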